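\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\IP}{\mathbb P}
\newcommand{\IE}{\mathbb E}
\newcommand{\DP}{\mathrm P}
\newcommand{\DE}{\mathrm E}
\newcommand{\e}{\varepsilon}
\newcommand{\hb}{\hat\beta}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\MD}{\mathscr D}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\lto}{\rightsquigarrow}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

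\title{Fluctuations of the two-dimensional KPZ equation with an arbitrary quadratic nonlinearity in the entire subcritical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the two-dimensional KPZ equation with nonlinearity $\frac12\nabla h\cdot Q\nabla h$, regularized at scale $\e$, with noise of strength $\hb\sqrt{2\pi/\log\e^{-1}}$. Its limit has been identified in two cases: for scalar $Q$, by the Cole--Hopf transformation, and for traceless $Q$, by a Gaussian invariant measure. Neither tool is available for other $Q$.

We treat every symmetric matrix $Q$. When $\hb^2\det Q<1$, we prove that the fluctuations converge to an Edwards--Wilkinson equation with an explicit renormalized diffusion matrix and noise strength. These coefficients solve Wolf's one-loop renormalization group equations. The condition is sharp: there is a phase transition at $\hb=(\det Q)^{-1/2}$ if $\det Q>0$, and none if $\det Q\le0$. This establishes Wolf's dichotomy in the weak coupling limit.

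The proof uses weighted heat kernel bounds for the linearized equation, homogenization at every scale, and Gaussian isoperimetry.
\end{abstract}

\noindent\textbf{Keywords}: KPZ equation, anisotropic KPZ equation, Edwards--Wilkinson equation, renormalization group, homogenization.\\
\textbf{AMS subject classifications}: Primary 60H15. Secondary 60K37, 60F05, 82C28.

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and Main result}

For a growing surface without rotational symmetry, the KPZ equation \cite{KPZ} reads
\begin{equation}\label{eq:formal}
\partial_th=\tfrac12\Delta h+H(\nabla h)+\beta\xi,\qquad H(p)=\tfrac12\,p\cdot Qp .
\end{equation}
Here $\xi$ is a space-time white noise on $[0,\infty)\times\R^2$. The symmetric matrix $Q$ is the Hessian of the growth velocity as a function of the slope, in coordinates that make the diffusion isotropic. From a one-loop computation, Wolf \cite{W91} predicted that the sign of $\det Q$ decides the large-scale behavior. The effective coupling should grow if $\det Q>0$ and decay if $\det Q\le0$.

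Dimension two is critical for \eqref{eq:formal}, and no solution theory applies. We fix an even probability density $\phi\in C_c^\infty(\R^2)$, put $\phi_\e=\e^{-2}\phi(\cdot/\e)$ and $\xi_\e=\phi_\e*\xi$, and study the weak coupling limit
\begin{equation}\label{eq:KPZ}
\partial_th_\e=\tfrac12\Delta h_\e+H(\nabla h_\e)+\beta_\e\xi_\e,\quad h_\e(0)=h_0,\qquad \beta_\e^2\log\e^{-1}\to2\pi\hb^2,
\end{equation}
with $\hb>0$ and $h_0\in C_c^\infty(\R^2)$. By the solution we mean the limit of the spatially periodic solutions as the period tends to infinity; see Subsection \ref{sub:prelim}.

Two cases are understood. For $Q=I$, the function $e^{h_\e}$ solves a linear equation and is a directed polymer partition function. Caravenna, Sun and Zygouras \cite{CSZ17} found a phase transition at $\hb=1$. Tightness \cite{CD20} and Edwards--Wilkinson fluctuations \cite{G20} were proved for small $\hb$, and the latter for all $\hb<1$ in \cite{CSZ20}. Nakajima and Nakashima \cite{NN23} extended this to general initial conditions. At $\hb=1$ the polymer model has non-Gaussian limits \cite{CSZ23,B26}.

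For $Q=\mathrm{diag}(1,-1)$, a Fourier cutoff of the nonlinearity leaves the Gaussian free field invariant \cite{CES21}. Using this, Cannizzaro, Erhard and Toninelli \cite{CET23} obtained the weak coupling limit of the stationary solution for every value of the coupling.

These methods depend on exact structures that are lost under an arbitrarily small perturbation of $Q$. A linear change of variables does not restore them, since it also changes the Laplacian. To our knowledge, the limit has not been identified for any $Q$ that is neither scalar nor traceless, even for small $\hb$.

Let $q_1,q_2$ be the eigenvalues of $Q$ and $\gamma=(q_1-q_2)^2/4$. For $\tau\ge0$ with $\tau\det Q<1$, define
\begin{equation}\label{eq:nuD}
\nu(\tau)=I+\frac{\tau\,\big(Q^2-(\det Q)I\big)}{2\big(1+\sqrt{1-\tau\det Q}\big)},\qquad
D(\tau)=\frac{(1+\gamma\tau)^{3/2}}{1-\tau\det Q}.
\end{equation}
The matrix $\nu(\tau)$ is positive definite, with determinant $1+\gamma\tau$.

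\begin{theorem}\label{th:EW}
Let $Q$ be any symmetric matrix and suppose $\hb^2\det Q<1$. With $\nu=\nu(\hb^2)$ and $D=D(\hb^2)$, let $\bar h$ and $\mathscr U$ solve
\begin{align*}
\partial_t\bar h&=\tfrac12\nabla\cdot\nu\nabla\bar h+H(\nabla\bar h),&\bar h(0)&=h_0,\\
\partial_t\mathscr U&=\tfrac12\nabla\cdot\nu\nabla\mathscr U+Q\nabla\bar h\cdot\nabla\mathscr U+\sqrt D\,\xi,&\mathscr U(0)&=0 .
\end{align*}
Then, jointly for finitely many $t>0$ and $\varphi,h_0\in C_c^\infty(\R^2)$, as $\e\to0$,
\[
\frac1{\beta_\e}\int\varphi(x)\big(h_\e(t,x)-\IE h_\e(t,x)\big)\dd x\ \xrightarrow{(d)}\ \int\varphi(x)\,\mathscr U(t,x)\dd x .
\]
\end{theorem}

The second theorem gives the one-point law and shows that the condition on $\hb$ marks a phase transition. Write $h_\e^0$ for the solution with $h_0=0$.

\begin{theorem}\label{th:point}
If $\hb^2\det Q<1$, then for $t>0$ and $x\in\R^2$,
\[
h_\e(t,x)-\IE h^0_\e(t,x)\ \xrightarrow{(d)}\ \mathcal N\big(\bar h(t,x),\sigma^2(\hb)\big),\qquad
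\sigma^2(\hb)=\int_0^{\hb^2}\frac{1+\gamma\tau}{1-\tau\det Q}\dd\tau ,
\]
and $\sup_{t\le1}\Var h_\e^0(t,0)$ stays bounded. If $\hb^2\det Q\ge1$, this supremum tends to infinity.
\end{theorem}

\begin{rem}\label{rem:ODE}
The pair \eqref{eq:nuD} is the solution, started from $(I,1)$, of
\begin{equation}\label{eq:ODE}
\nu'=\frac{D\big(2Q\nu^{-1}Q-\tr(\nu^{-1}Q)\,Q\big)}{4\sqrt{\det\nu}},\quad
D'=\mathsf c\,D^2,\quad
\mathsf c=\frac{(\tr\nu^{-1}Q)^2+2\tr\big((\nu^{-1}Q)^2\big)}{8\sqrt{\det\nu}} .
\end{equation}
To check this, diagonalize $Q$ and put $a_i=q_i/\nu_i$ and $G=D/\sqrt{\det\nu}$. The system becomes
\[
\nu_1'=\tfrac14Gq_1(a_1-a_2),\qquad \nu_2'=\tfrac14Gq_2(a_2-a_1),\qquad G'=\tfrac14G^2(a_1+a_2)^2 .
\]
For \eqref{eq:nuD} one has $a_1+a_2=(q_1+q_2)/(1+\gamma\tau)$ and $a_1-a_2=(q_1-q_2)\sqrt{1-\tau\det Q}/(1+\gamma\tau)$, and the three equations follow. In the variables $\mathsf g=Ga_1^2$ and $\mathsf r=a_2/a_1$ they give $\mathsf g'=\frac14\mathsf g^2(\mathsf r^2+4\mathsf r-1)$ and $\mathsf r'=\frac14\mathsf g\mathsf r(1-\mathsf r^2)$. Up to normalization, this is the one-loop flow of \cite{W91}.
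\end{rem}

\begin{rem}
For $Q=I$ we get $\nu=I$ and $D=(1-\hb^2)^{-1}$, as in \cite{CSZ20,NN23}. For $Q=\mathrm{diag}(1,-1)$ we get $\nu=DI$ and $D=(1+\hb^2)^{1/2}$. This is the constant of \cite{CET23}, with $\hb^2=2\hat\lambda^2/\pi$, although our regularization and initial condition are different. We do not identify the limit when $\hb^2\det Q\ge1$, and we do not treat fixed coupling.
\end{rem}

\begin{rem}
We replace the polymer by the diffusion associated with the linearized equation, as in the adjoint method of Evans \cite{E10}. Gaussian concentration and Malliavin calculus were applied to the case $Q=I$ in \cite{CD20,G20}. Scale-by-scale homogenization was developed for critical divergence-free Gaussian drifts in \cite{CMOW22,ABK24}, and the use of compactness to improve regularity estimates goes back to \cite{AL87}. We also use the method of Nash \cite{N58} and the exponential change of variables for equations of quadratic growth \cite{K00}. Our drift is neither Gaussian nor divergence free, and its law is unknown. The main new step is an a priori estimate for it, Proposition \ref{pr:apriori}, which holds as long as the flow \eqref{eq:ODE} exists.
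\end{rem}

\noindent\textbf{Note:} Constants $C,c,\alpha>0$ may change between occurrences, and $\alpha\le1/2$ is a small exponent. We write $\rho_t$ for the standard heat kernel, $\langle\cdot\rangle_U$ for the average over $U$, and $\wto$ for convergence against $C_c$ test functions.

\smallskip
\noindent\textbf{Organization of the article.} Section \ref{sec:est} concerns diffusions with a deterministic drift that satisfies a scale-invariant regularity condition. Section \ref{sec:proof} shows that the drift given by the KPZ equation satisfies this condition, derives \eqref{eq:ODE}, and proves the theorems. The idea is explained in Subsection \ref{sub:prelim}.

\section{Some Estimates for the Linearized Equation}\label{sec:est}

Let $b$ be a continuous vector field on $[0,1]\times\R^2$, bounded together with its spatial derivatives, and let $\cL=\frac12\Delta+b\cdot\nabla$. Let $\DP_z$ be the law of the diffusion $\mathrm dX=b\dd t+\mathrm dW$, started from the space-time point $z$ and stopped at time $1$. Let $p$ be its transition density, and put
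\[
m(t,y)=\int p(0,x;t,y)\dd x,\qquad k(s,x;t,y)=\frac{p(s,x;t,y)}{m(t,y)},\qquad \mathbf P=\int\DP_{0,x}\dd x .
\]
Under $\mathbf P$, the time-reversed process has drift $\nabla\log m-b$ and transition density $k(s,x;t,y)m(s,x)$. For $z=(t,x)$ define
\begin{equation}\label{eq:R}
\cR(z,r)=(\rho_{r^2}*m^4)(z)\,(\rho_{r^2}*m^{-4})(z)+r^{-2}\,\DE_z|X_{t+r^2}-x|^2 .
\end{equation}
We call $b$ \emph{$K$-regular} if $\cR(z,r)\le K$ for all $z$ and all $0<r\le1$. This is assumed throughout the section. Constants depend on $b$ only through $K$.

\subsection{Heat kernel bounds}

By the strong Markov property, $X$ leaves $B(x,4\sqrt Kr)$ within time $r^2$ with probability at most $1/2$. Iteration gives exponential tails. Splitting the time interval into $C\lambda^2$ parts then gives, for every $\lambda>0$,
\begin{equation}\label{eq:disp}
\DE_{s,x}\exp\Big(\lambda\sup_{s\le t\le s+r^2}|X_t-x|/r\Big)\le C_\lambda .
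\end{equation}

At each time, $m^4$ is a Muckenhoupt $A_2$ weight on bounded scales. Let $U$ be a ball or square of bounded diameter $l$, and let $\hat m=m/\langle m\rangle_U$. The reverse H\"older inequality for $A_2$ weights \cite{CF74} gives
\begin{equation}\label{eq:RH}
\langle\hat m^{4+\alpha}+\hat m^{-4-\alpha}\rangle_U\le C .
\end{equation}
The embedding $W^{1,8/5}\subset L^8$ and H\"older's inequality then give
\begin{equation}\label{eq:Sob}
\big\langle|g-\langle g\rangle_U|^8\big\rangle_U^{1/4}\le Cl^2\langle\hat m|\nabla g|^2\rangle_U .
\end{equation}

The volume $V(t,x,r)=\int_{B(x,r)}m(t,y)\dd y$ is doubling in space. By \eqref{eq:disp} it changes by a bounded factor during time $r^2$. Hence, for $r'\le r\le1$ and $|t-t'|\le r^2$,
\begin{equation}\label{eq:vol}
c\,(r'/r)^Ce^{-C|x-x'|/r}\le\frac{V(t',x',r')}{V(t,x,r)}\le Ce^{C|x-x'|/r}.
\end{equation}

\begin{lemma}\label{lem:HK}
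Let $r=\sqrt{t-s}$.
\begin{enumerate}
\item[(i)] For every $\lambda>0$, $\ k(s,x;t,y)\le C_\lambda e^{-\lambda|x-y|/r}/V(s,x,r)$.
\item[(ii)] Let $\psi$ and $\nabla\psi$ be bounded, and let $|(\partial_t+\cL)\psi|\le\frac\Lambda2|\nabla\psi|^2$ on $[s,t]\times\R^2$. Then $|\psi(s,x)-\psi(s,x')|\le C(|x-x'|/r)^\alpha$, where $C,\alpha$ depend only on $K,\Lambda,\|\psi\|_\infty$.
\item[(iii)] $\|p(s,x;t,\cdot)-p(s,x';t,\cdot)\|_1\le C(|x-x'|/r)^\alpha$. This bound and \eqref{eq:disp} also hold for the reversed process.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $\varrho=k(s,x;s+\sigma,\cdot)$ and $\mathcal I(\sigma)=\int m\varrho^2$, so that $\mathcal I'=-\int m|\nabla\varrho|^2$. Apply \eqref{eq:Sob} on a tiling by squares $U$ of side $\delta\sqrt\sigma$. By \eqref{eq:disp} and \eqref{eq:vol},
\[
\mathcal I+C\delta^2\sigma\mathcal I'\le\sum_U\frac{\DP_{s,x}(X_{s+\sigma}\in U)^2}{\int_Um}\le\frac{C_\delta}{V(s,x,\sqrt\sigma)} .
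\]
Multiply by $\sigma^{1/(C\delta^2)-1}$ and integrate. For small $\delta$, \eqref{eq:vol} gives $\mathcal I(\sigma)\le C/V(s,x,\sqrt\sigma)$.

Let $M$ be the supremum of $\hat k=k(s,x;t,y)V(t,y,r)e^{\lambda|x-y|/r}$ over all arguments. It is finite because $b$ and $\log m$ are bounded. With $u=(s+t)/2$,
\[
k(s,x;t,y)=\DE_{s,x}k(u,X_u;t,y)=\int k(s,x;u,\cdot)\,k(u,\cdot\,;t,y)\,m(u,\cdot).
\]
The first expression and \eqref{eq:disp} give $\hat k\le C_\lambda Me^{-(\sqrt2-1)\lambda|x-y|/r}$. This is at most $M/2$ when $|x-y|\ge C'_\lambda r$. For $|x-y|\le C'_\lambda r$, apply the Cauchy--Schwarz inequality to the second expression. Since $\int k(u,\cdot\,;t,y)m(u,\cdot)=1$, we get $\hat k\le C_\lambda\sqrt M$. Thus $M\le C_\lambda$. This proves (i), and shows that the reversed process is regular too.

(ii), (iii) We first claim that
\begin{equation}\label{eq:overlap}
\int p(s,x;t,\cdot)\wedge p(s,x';t,\cdot)\ge c\qquad\text{if }|x-x'|\le r .
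\end{equation}
It suffices to show that if $(\partial_t+\cL)\psi=0$, $0\le\psi\le1$ and $\psi(s,x)\ge1/2$, then $\psi(s,x')\ge c$. For large $M$ put $g=-\log(\psi+e^{-M})$. Then $-1\le g\le M$ and $(\partial_t+\cL)g=\frac12|\nabla g|^2$, so $\DE_z\int|\nabla g|^2\le4M$ from every starting point.

Choose a ball $U$ of radius $Cr$ that the paths from $x$ and $x'$ each leave with probability at most $1/6$. Start the diffusion from $m(s,\cdot)$ restricted to a sufficiently large multiple of $U$. By \eqref{eq:disp} for the reversed process, its density remains at least $m/2$ on $U$. Hence $r^2\langle\hat m|\nabla g(u)|^2\rangle_U\le CM$ for some $u\in[s+r^2/2,t]$. By (i) and \eqref{eq:Sob}, from either $x$ or $x'$,
\[
\DE\big[|g(u,X_u)-\langle g(u)\rangle_U|;\,X_u\in U\big]\le C\sqrt M .
\]
From $x$, the event $\{\psi(u,X_u)\ge1/4,\ X_u\in U\}$ has probability at least $1/6$. Therefore $\langle g(u)\rangle_U\le C\sqrt M$, and
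\[
g(s,x')\le\DE_{s,x'}g(u,X_u)\le C\sqrt M+M/6\le M/2 .
\]
This proves \eqref{eq:overlap}.

Now let $\psi$ be as in (ii), and put $M=\sup_{u<t}(t-u)^{\alpha/2}[\psi(u)]_{C^\alpha}$. Let $l=|x-x'|$ with $2l^2\le t-u$. The processes $e^{\pm\Lambda\psi(\cdot,X)}$ are submartingales. By convexity of the logarithmic moment generating function,
\[
\psi(u,x)-\psi(u,x')\le\DE\psi(u+l^2,Y)-\DE\psi(u+l^2,Y').
\]
Here $Y,Y'$ have the laws of $X_{u+l^2}$ from $x,x'$, tilted by $e^{\Lambda\psi}$ and $e^{-\Lambda\psi}$ respectively. The tilts are bounded above and below. So there is a coupling with $\DP(Y\ne Y')\le1-c$ and $\DE|Y-Y'|\le Cl$. It gives
\[
(t-u)^{\alpha/2}\,l^{-\alpha}\big(\psi(u,x)-\psi(u,x')\big)\le(1-c)^{1/2}C^\alpha M .
\]
For small $\alpha$ the factor in front of $M$ is less than one. For larger $l$ the left side is at most $C\|\psi\|_\infty$. Thus $M\le C$. Part (iii) is the linear case, applied in each time direction.
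\end{proof}

By Chapman--Kolmogorov and \eqref{eq:disp}, $k$ is H\"older continuous in all variables away from $s=t$, at scale $r$ and with amplitude $1/V$. The decay in (i) dominates the growth in \eqref{eq:vol}. We use this to discard spatial tails without further comment.

\subsection{Square integrable forcing}

For a function $f$ with $\int\sup_x|f|^2\dd t<\infty$, extended by zero after time $1$, define
\[
|f|_t=\sup_x\|f(t)\|_{L^2(B(x,1))},\qquad\|f\|^2=\int|f|_t^2\dd t,
\]
\[
A^f_{s,t}=\int_s^tf(u,X_u)\dd u,\qquad w^f(s,x)=\DE_{s,x}A^f_{s,1}.
\]
A law at time $s$ is \emph{diffuse at scale $r$} if, for some $x$ and all $\lambda$, its density is at most $C_\lambda e^{-\lambda|y-x|/r}m(s,y)/V(s,x,r)$. By Lemma \ref{lem:HK}, a point start becomes diffuse at scale $r$ after time $r^2$, and a diffuse law stays diffuse for times of order $r^2$. If $X_t$ is diffuse at scale $r$, then $\DE|f(t,X_t)|\le C|f|_t/r$ by \eqref{eq:RH}. The Markov property and Young's convolution inequality give, for such a start,
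\begin{equation}\label{eq:diag}
\DE\iint_{s<t<t'<s+Cr^2,\ t'-t<\sigma}|f(t,X_t)f(t',X_{t'})|\dd t\dd t'\le C\frac{\sqrt\sigma}r\|f\|^2 .
\end{equation}
Next interpolate, on squares of side $\sqrt{t-s}$, between Lemma \ref{lem:HK}(iii) and the $L^4$ bound on $p$ given by (i) and \eqref{eq:RH}. This yields
\[
|(\DE_{s,x}-\DE_{s,x'})f(t,X_t)|\le C|x-x'|^\alpha(t-s)^{-(1+\alpha)/2}|f|_t,
\]
and hence
\begin{equation}\label{eq:far}
|w^f(s,x)-w^f(s,x')|\le C\Big(\frac{|x-x'|}{\sqrt\sigma}\Big)^\alpha\|f\|\qquad\text{if $f=0$ before time }s+\sigma .
\end{equation}

The function $w^f$ is not bounded by $\|f\|$, because the bound diverges logarithmically over scales. The divergence disappears after centering.

\begin{lemma}\label{lem:key}
For a point start or a diffuse start at time $s$,
\[
\DE\exp\big(A^f_{s,1}-\DE A^f_{s,1}\big)\le\exp(C\|f\|^2).
\]
\end{lemma}

\begin{proof}
Say that $Y$ has size $a$ if $\DE e^{\lambda|Y|}\le Ce^{C\lambda^2a^2}$ for all $\lambda>0$. If $Y$ is also centered, then $\DE e^{\lambda Y}\le e^{C\lambda^2a^2}$.

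(Step 1) For a start that is diffuse at scale $r$ around $x$, and $t\le s+Cr^2$, the variable $A^{|f|}_{s,t}$ has size $\|f\|$. Indeed, summing \eqref{eq:Sob} over squares of side $l\le1$ gives
\[
\int m|f|\varrho^2\le C|f|_u\Big(l\int m|\nabla\varrho|^2+l^{-1}\int m\varrho^2\Big)
\]
at time $u$. Let $m\varrho$ be the density of $X_u$ weighted by $\exp(2A^{|f|}_{s,u})$. With $l=1\wedge c|f|_u^{-1}$,
\[
\frac{\mathrm d}{\mathrm du}\int m\varrho^2=-\int m|\nabla\varrho|^2+4\int m|f|\varrho^2\le C(1+|f|_u^2)\int m\varrho^2 .
\]
Thus $\int m\varrho^2\le Ce^{C\|f\|^2}/V(s,x,r)$. By Cauchy--Schwarz, $\DE\exp(2A^{|f|}_{s,t}-\lambda|X_t-x|/r)\le Ce^{C\|f\|^2}$ for large $\lambda$. A second application, with \eqref{eq:disp}, proves the claim.

(Step 2) For a point start, let $t_j=s+2^j(1-s)$ and let $d_j$, $j\le0$, be the increment of the martingale $\DE[A^f_{s,1}|\cF_t]$ over $[t_{j-1},t_j]$. Put $w_j(y)=\DE_{t_j,y}A^f_{t_{j+1},1}$. Then
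\[
d_j=\DE[Y_j|\cF_{t_j}]-\DE[Y_j|\cF_{t_{j-1}}],\qquad Y_j=A^f_{t_{j-1},t_{j+1}}+w_j(X_{t_j})-w_j(X_{t_{j-2}}).
\]
By Step 1, \eqref{eq:far} and \eqref{eq:disp}, conditionally on $\cF_{t_{j-2}}$ the variable $d_j$ is centered and has size
\[
a_j=\sum_{i\ge j}2^{-\alpha(i-j)/2}\|f1_{[t_{i-1},t_i]}\| .
\]
We have $\sum a_j^2\le C\|f\|^2$. Separate even and odd $j$ by Cauchy--Schwarz and condition successively. This proves the lemma for point starts.

For a diffuse start at scale $r$, split $f$ at time $s+r^2$. Step 1 and \eqref{eq:far} show that $w^f(s,X_s)$ minus its mean has size $\|f\|$. Conditioning on $X_s$ finishes the proof.
\end{proof}

The next lemma is our substitute for the Cole--Hopf transformation.

\begin{lemma}\label{lem:quad}
Let $w,\nabla w$ be bounded and $|(\partial_t+\cL)w+f|\le\frac\Lambda2|\nabla w|^2$ on $[s,t_1]\times\R^2$. Put $Y_t=w(t,X_t)+A^f_{s,t}$.
\begin{enumerate}
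\item[(i)] The processes $e^{\pm\Lambda Y}$ are submartingales, and for every $y\in\R$,
\[
\Lambda^2\,\DE\int_s^t|\nabla w|^2\le\DE\big[\cosh(2\Lambda(Y_t-y))-1\big].
\]
This part does not require regularity of $b$.
\item[(ii)] If $w(t_1)=0$ and $\|f\|\le R$, then for point or diffuse starts
\[
\DE e^{\lambda|Y_t-\DE Y_t|}\le C_{\lambda,\Lambda,R},\qquad \DE\int_s^{t_1}|\nabla w|^2\le C_{\Lambda,R}.
\]
\item[(iii)] Suppose that $f=0$, or that $f$ is bounded and $(\partial_t+\cL)w+f=0$. Then
\[
\DE_{t,x}\int_t^{(t+\sigma)\wedge t_1}|\nabla w|^2\le C\sigma^\alpha,\qquad \DE_{t,x}\exp\Big(\lambda\int_t^{t_1}|\nabla w|^2\Big)\le C_\lambda ,
\]
with constants depending also on $\Lambda$, $\|f\|_\infty$ and $\|w(t_1)\|_{C^1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The process $Y$ has martingale part $\int\nabla w\cdot\mathrm dW$ and drift bounded by $\frac\Lambda2|\nabla w|^2$. So (i) follows from It\^o's formula.

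For (ii), set $f=0$ after $t_1$. By (i) and Lemma \ref{lem:key},
\[
\pm w(t,x)\le\Lambda^{-1}\log\DE_{t,x}\exp(\pm\Lambda A^f_{t,1})\le\pm w^f(t,x)+C\Lambda R^2 .
\]
Hence $Y_t-\DE[A^f_{s,1}|\cF_t]$ is bounded. Both claims follow from Lemma \ref{lem:key} and (i).

In (iii), $w$ is bounded, and $|w(t,x)-w(t_1,x)|\le C\sqrt{t_1-t}$ by (i) and \eqref{eq:disp}. With Lemma \ref{lem:HK}(ii), or Duhamel's formula in the linear case, this makes $w$ uniformly H\"older in space. Then (i) gives the first bound, and Khas'minskii's lemma gives the second.
\end{proof}

For Brownian motion, Lemmas \ref{lem:key} and \ref{lem:quad}(ii) hold on any time interval with the norm of $L^2(\mathrm dt\,\mathrm dx)$, by scaling. We deduce an endpoint maximal regularity estimate for large data. Related estimates appear in \cite{CG21}. The last step of the proof is Hedberg's argument \cite{H72}.

\begin{lemma}\label{lem:PDE}
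Let $a$ be a constant matrix with $\kappa^{-1}\le a\le\kappa$. Let $w$ be smooth on $[s,t_1]\times\R^2$ and rapidly decaying in space, with $w(t_1)=0$. Suppose
\[
|(\partial_t+\tfrac12\nabla\cdot a\nabla)w|\le\tfrac\Lambda2|\nabla w|^2+g,
\]
where $g\ge0$ is bounded and $\|g\|_2\le R$. Then
\[
\|\nabla w\|_4+\|\nabla^2w\|_2+\sup_t\|\nabla w(t)\|_2\le C(\kappa,\Lambda,R).
\]
\end{lemma}

\begin{proof}
We may take $a=I$. Extend $w$ and $g$ by zero after $t_1$. Lemma \ref{lem:quad} applies with $b=0$ and some $|f|\le g$. Let $\cM$ be the parabolic maximal operator. Fix $r>0$ and a point $z$, and count time from $z$.

By Lemma \ref{lem:quad}(ii), for each $M>1$ there is $t\in[r^2,Mr^2]$ with $t\,\DE_z|\nabla w(t,X_t)|^2\le C/\log M$. The Gaussian Poincar\'e inequality gives
\[
\DE_z|Y_t-\DE_zY_t|\le C(\log M)^{-1/2}+CMr^2\cM g(z).
\]
By Lemma \ref{lem:quad}(i),(ii) and Cauchy--Schwarz, $\DE_z\int_0^t|\nabla w|^2\le C(\DE_z|Y_t-\DE_zY_t|)^{1/2}$. So for every $\delta>0$,
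\[
\DE_z\int_0^{r^2}|\nabla w|^2\le\delta^2+C_\delta r^2\cM g(z).
\]
Write Duhamel's formula for $\nabla w(z)$ over $[0,u]$ and average over $u\in[0,r^2]$. We obtain
\[
|\nabla w(z)|\le\delta/r+C_\delta\sqrt{\cM g(z)}+Cr\,\cM(|\nabla w|^2+g)(z).
\]
Optimizing in $r$ gives $|\nabla w|^2\le C\delta\,\cM(|\nabla w|^2)+C_\delta\cM g$. Since $\cM$ is bounded on $L^2$, a small $\delta$ yields the bound on $\|\nabla w\|_4$. The other two bounds follow from the energy estimate for the heat equation.
\end{proof}

\subsection{Linear response}

A dot denotes the derivative at $\delta=0$ when $b$ is replaced by $b+\delta Q\nabla w^f$. Let $N_{s,t}=\int_s^tQ\nabla w^f\cdot\mathrm dW$. By Girsanov's theorem, for a functional $G$ of the path on $[s,t]$,
\[
(\DE_{s,x}G)^{\textstyle\cdot}=\DE_{s,x}[GN_{s,t}],\qquad\mu(t,y):=\frac{\dot m}m(t,y)=\mathbf E[N_{0,t}\,|\,X_t=y].
\]
Since $\int_s^1\nabla w^f\cdot\mathrm dW=A^f_{s,1}-w^f(s,X_s)$, Lemma \ref{lem:key} and the Burkholder--Davis--Gundy inequality give
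\begin{equation}\label{eq:N}
\|N_{s,t}\|_{L^q(\DP_{s,x})}\le C_q\|f\|\qquad(q<\infty).
\end{equation}
Split $f$ at time $s+\sigma'$, where $\sigma'\ge2\sigma$. By \eqref{eq:far} and \eqref{eq:diag}, the later and earlier parts contribute to $\DE N_{s,s+\sigma}^2$ at most
\begin{equation}\label{eq:split}
C(\sigma/\sigma')^\alpha\|f\|^2\qquad\text{and}\qquad C\sqrt{\sigma'}\,r^{-1}\|f\|^2,
\end{equation}
respectively. The second bound is for a start that is diffuse at scale $r\ge\sqrt{\sigma'}$.

With $\Phi(u,y)=\DE_{u,y}X_t$, define the matrix
\[
\Gamma_{ij}(s,x;t)=\DE_{s,x}\int_s^t\nabla\Phi_i\cdot Q\nabla\Phi_j\dd u .
\]
It measures the effective nonlinearity at scale $\sqrt{t-s}$.

\begin{lemma}\label{lem:resp}
Let $r=\sqrt{t-s}$ in (i) and (ii).
\begin{enumerate}
\item[(i)] For $\psi(x)=\DE_{s,x}g(X_t)$ and $q>1$, we have $|\dot\psi(x)|\le C_q\|f\|\,\|g(X_t)\|_{L^q(\DP_{s,x})}$. If $|g(y)|\le(1+|y-x|/r)^2$ and $|x-x'|\le r$, then $|\dot\psi(x)-\dot\psi(x')|\le C\|f\|(|x-x'|/r)^\alpha$.
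\item[(ii)] $|\Gamma(s,x;t)|\le Cr^2$ and $|\dot\Gamma(s,x;t)|\le Cr^2\|f\|$.
\item[(iii)] For all $t,x$ and $r\le1$ there is a number $\mu_0$ such that, for all $x'$ and $q<\infty$,
\[
\langle|\mu(t,\cdot)-\mu_0|^q\rangle_{B(x',r)}^{1/q}\le C_q(1+|x-x'|/r)\|f\| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first bound follows from \eqref{eq:N}. Conditioning at time $s+\sigma$ and using Lemma \ref{lem:HK}(iii), we get
\begin{equation}\label{eq:sliver}
|\DE_{s,x}[g(X_t)N_{s,s+\sigma}]|\le C(\sigma/r^2)^\alpha\|f\| .
\end{equation}
The rest of $\dot\psi$ is the expectation of a function of $X_{s+\sigma}$. Its increment is at most $C(|x-x'|/\sqrt\sigma)^\alpha\|f\|$. Take $\sigma=r|x-x'|/2$.

(ii) All $L^q$ norms of $\int|\nabla\Phi|^2$ are $O(r^2)$, by \eqref{eq:disp}. The derivative of $\Gamma$ has one term containing $N_{s,t}$ and two containing $\nabla\dot\Phi$. Since $(\partial_t+\cL)\dot\Phi_i=-Q\nabla w^f\cdot\nabla\Phi_i$,
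\[
\DE\int|\nabla\dot\Phi_i|^2=\Var\Big(\int Q\nabla w^f\cdot\nabla\Phi_i\Big)\le Cr^2\|f\|^2 .
\]
Cauchy--Schwarz bounds all three terms.

(iii) Fix $\sigma\le r^2$. Cut $[0,t]$ at the times $t-2^j\sigma$, $j\ge0$, and decompose $\mu$ accordingly. For the last interval and a ball $U$ of radius $r$, Jensen's inequality gives
\[
\int_Um\,\big|\mathbf E[N_{t-\sigma,t}|X_t=\cdot]\big|^q\le\mathbf E\big[|N_{t-\sigma,t}|^q;X_t\in U\big].
\]
By \eqref{eq:N}, \eqref{eq:split}, \eqref{eq:RH} and interpolation, this piece has averaged $L^q(U)$ norm at most $C_q(\sigma/r^2)^{\alpha_q}\|f\|$.

The piece coming from $[t-2v,t-v]$ is the value at $u=t$ of
\[
\int m(t-2v,x)\,\DE_{t-2v,x}\big[N_{t-2v,t-v}\,k(t-v,X_{t-v};u,y)\big]\dd x .
\]
For $u\in[t-v/2,t]$, this function of $(u,y)$ is bounded by $C\|f\|$ and is harmonic for the reversed process. So its increments at time $t$ are at most $C(|y-y'|/\sqrt v)^\alpha\|f\|$. An interval truncated at time $0$ is treated in the same way. Take $\sigma=r^2$ and sum over $v=2^j\sigma$.
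\end{proof}

\subsection{Homogenization}

Consider a sequence of $K$-regular drifts, points $z_n=(t_n,x_n)$ and radii $r_n\le1$. Rescale by $(t,x)\mapsto(t_n+r_n^2t,x_n+r_nx)$, multiply $b$ by $r_n$ and $f$ by $r_n^2$, and normalize $m$ so that $(\rho_1*m)(0,0)=1$. The $L^2$ norm of $f$ and the estimates above are unchanged. Assume that the rescaled time intervals $J_n\ni0$ converge to an interval $J$, possibly unbounded. We usually omit $n$. A point of $J\times\R^2$ stands for any sequence of points of $J_n\times\R^2$ converging to it.

Let $a(t)$ be a bounded, uniformly positive definite matrix function on $J$. Bars will refer to the Gaussian process with generator $\bar\cL=\frac12\nabla\cdot a(t)\nabla$. We say that the sequence \emph{homogenizes to $a$} if:
\begin{enumerate}
\item[(H1)] $\DP_z\Rightarrow\bar\DP_z$ on bounded time intervals, for every $z\in J\times\R^2$;
\item[(H2)] $m(t,\cdot)\wto1$ for every $t\in J$;
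\item[(H3)] $\Gamma(s,\cdot\,;t)\to(t-s)Q$ in $L^1_{\rm loc}$, for all fixed rational $s<t$ interior to $J$.
\end{enumerate}
Assume this for the rest of the section. By equicontinuity, $k\to\bar p$ locally uniformly on $\{s<t\}$. A diffuse start now means a density $\varphi_nm(s,\cdot)$, diffuse at scale $1$, with $\varphi_n$ converging locally uniformly.

For functionals of the path on a bounded time interval, write $F_n\lto F$ if for each $\delta>0$ there is a bounded continuous functional $F'$ with
\[
\limsup\DE|F_n-F'|+\bar\DE|F-F'|<\delta .
\]
This implies convergence in law, jointly with $X$. Write $f_n\wto_m\bar f$ if $\|f_n\|$ is bounded and $mf_n\wto\bar f\in L^2(J\times\R^2)$.

\begin{lemma}\label{lem:hom}
(i) If $f_n\wto_m\bar f$ and the start is diffuse, then $A^{f_n}_{s,t}\lto A^{\bar f}_{s,t}$.

(ii) For a point or diffuse start, let $F_n\lto F$ and $G_n\lto G$ be bounded in $L^4$. Let $\zeta_n,\eta_n$ be their integrands in the martingale representation with respect to $\mathrm dW$. Let $\zeta,\eta$ be those of $F,G$ with respect to $\mathrm dX$ under $\bar\DP$. Then, on every subinterval,
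\[
\int\zeta_n\cdot Q\eta_n\lto\int\zeta\cdot Q\eta,\qquad\int\zeta_n\cdot\eta_n\lto\int\zeta\cdot a\eta .
\]
\end{lemma}

\begin{proof}
(i) For $g\in C_c$, the quantity $\DE(A^{f_n-g}_{s,t})^2$ is a quadratic form in $m(f_n-g)$. This function converges weakly in $L^{4/3}_{\rm loc}$ to $\bar f-g$. The kernel of the form converges locally uniformly away from equal times, and nearby times are controlled by \eqref{eq:diag}. So the limit is $\bar\DE(A^{\bar f-g}_{s,t})^2\le C\|\bar f-g\|_2^2$. Let $g\to\bar f$.

(ii) Approximate $F$ in $L^2(\bar\DP)$ by
\[
F'=F_0(X_s)+\sum_i\zeta^i\cdot(X_{t_{i+1}}-X_{t_i}).
\]
Here the $t_i>s$ are rational, and $F_0$ and the adapted coefficients $\zeta^i$ are bounded and continuous. Then $\|F_n-F'\|_{L^2(\DP)}\to\|F-F'\|_{L^2(\bar\DP)}$. By (H1), replacing $X_{t_i}$ in each increment by $\DE[X_{t_{i+1}}|\cF_{t_i}]$ changes $F'$ by $o(1)$ in $L^2$. Do the same for $G$, on the same partition.

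By It\^o's isometry it suffices to treat these approximations. For them, the first integral is
\[
\sum_i\zeta^i\cdot\Gamma(t_i,X_{t_i};t_{i+1})\eta^i
\]
plus a sum of martingale differences with variance $O(\sum(t_{i+1}-t_i)^2)$. Use (H3) and refine the partition. For the second integral, $\Gamma$ is replaced by the covariance matrix of the increment, which converges by (H1).
\end{proof}

\begin{lemma}\label{lem:resplim}
Let $f_n\wto_m\bar f$ and $\mathsf v(s)=Q\int_{u>s}\nabla\bar p_{s,u}*\bar f(u)\dd u$. For continuous $g$ of at most quadratic growth and $s<s'\le t$,
\begin{equation}\label{eq:resp1}
\DE_{s,x}[g(X_t)N_{s,s'}]\to\int_s^{s'}\bar p_{s,u}*\big(\mathsf v(u)\cdot\nabla\bar p_{u,t}*g\big)(x)\dd u .
\end{equation}
Modulo constants, $\mu(t,\cdot)$ converges in every $L^q_{\rm loc}$, $q<\infty$, to a function $\bar\mu$ with
\begin{equation}\label{eq:resp2}
\nabla\bar\mu=-\int_{s<t}\nabla\bar p_{s,t}*\dv\mathsf v(s)\dd s .
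\end{equation}
All time integrals are restricted to $J$.
\end{lemma}

\begin{proof}
By \eqref{eq:sliver} we may replace $N_{s,s'}$ by $N_{s+\sigma,s'}$ with $\sigma$ small. By \eqref{eq:split} we may cut off $f_n$ at a large time $T$. The law at time $s+\sigma$ is a diffuse start. Lemma \ref{lem:hom}, applied to $g(X_t)$ and $A^{f_n}_{s+\sigma,T}$, gives \eqref{eq:resp1}.

For $\mu$, use the decomposition in the proof of Lemma \ref{lem:resp}(iii). The last piece is uniformly small for small $\sigma$. The pieces in the distant past have uniformly small total oscillation. Each remaining piece is equicontinuous. Its integral against $g\,m(t)$ has the form $\int m(s,x)\DE_{s,x}[g(X_t)N_{s,s'}]\dd x$, so \eqref{eq:resp1} and (H2) identify its limit.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $a$ be constant, and let $\bar w$ be smooth with bounded derivatives on $[s,t_1]\times\R^2\subset J\times\R^2$. Define $\tilde w$ by
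\[
(\partial_t+\cL)\tilde w=(\partial_t+\bar\cL)\bar w,\qquad\tilde w(t_1)=\bar w(t_1).
\]
For a point or diffuse start at time $s$, let $\tilde\DP=\cE\DP$ be the law of the diffusion with drift $b+Q\nabla\tilde w$.
\begin{enumerate}
\item[(i)] $\cE$ is bounded in every $L^q$, and $\limsup\DE\cE^2\le\bar\DE\exp\big(6|Q|^2\int\nabla\bar w\cdot a\nabla\bar w\big)$.
\item[(ii)] $\tilde w\to\bar w$ pointwise. Under $\DP$ and $\tilde\DP$, the integral $\int_s^{t_1}(H(\nabla\tilde w)-H(\nabla\bar w))$ along the path tends to zero in probability and has bounded exponential moments of all orders.
\item[(iii)] Let $\tilde p_t$ be the density of $X_t$ under $\tilde\DP$. Let $\bar p^{\,\bar w}_t$ be the corresponding density for the generator $\bar\cL+Q\nabla\bar w\cdot\nabla$. Then $\|\tilde p_t-m(t)\bar p^{\,\bar w}_t\|_1\to0$ for $t>s$, and also for $t=s$ if the start is diffuse.
\end{enumerate}
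\end{lemma}

\begin{proof}
The function $\tilde w$ is the expectation of a bounded continuous functional, whose martingale integrands under $\DP$ and $\bar\DP$ are $\nabla\tilde w$ and $\nabla\bar w$. Cauchy--Schwarz gives $(\DE\cE^2)^2\le\DE\exp(6\int|Q\nabla\tilde w|^2)$. So (i) and (ii) follow from (H1), Lemma \ref{lem:quad}(iii) and Lemma \ref{lem:hom}(ii).

For (iii), let $\bar\psi$ solve the backward equation for $\bar\cL+Q\nabla\bar w\cdot\nabla$ with $\bar\psi(t)=g\in C_c^\infty$. Define $\tilde\psi$ from $\bar\psi$ as we defined $\tilde w$ from $\bar w$. By It\^o's formula,
\[
\tilde\DE g(X_t)=\DE\tilde\psi(s,X_s)+\tilde\DE\int_s^t\big(\nabla\tilde\psi\cdot Q\nabla\tilde w-\nabla\bar\psi\cdot Q\nabla\bar w\big).
\]
The last term tends to zero by Lemma \ref{lem:hom}(ii). Hence $\tilde p_t\wto\bar p^{\,\bar w}_t$.

Removing the extra drift on $[t-\sigma,t]$ changes $\tilde p_t$ by $O(\sigma^\alpha)$ in $L^1$, by Lemma \ref{lem:quad}(iii). The resulting density is $m(t,y)\tilde\DE k(t-\sigma,X_{t-\sigma};t,y)$, and its second factor converges locally uniformly. Let $\sigma\to0$. If $t-s\to0$, remove the extra drift entirely and use \eqref{eq:disp} for the reversed process.
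\end{proof}

\subsection{Large perturbations}

The essential feature of the next proposition is that $K_0$ does not depend on $K$.

\begin{proposition}\label{pr:large}
For all $\kappa,R$ there is $K_0=K_0(Q,\kappa,R)\ge3$ with the following property. Let a sequence of $K$-regular drifts homogenize to a constant $a$ with $\kappa^{-1}\le a\le\kappa$. Suppose that all weak limit points of $m(0,\cdot)^{\pm4}$ are at most $\kappa$. Let $f_n\wto_m\bar f$ with $\|\bar f\|_2\le R$, and let
\[
(\partial_t+\cL)w+H(\nabla w)+f_n=0,\qquad w(\sup J_n)=0 .
\]
If the drifts $b'=b+Q\nabla w$ are also $K$-regular, then $\limsup\cR'(z_n,r_n)\le K_0$. Here and below, primes refer to $b'$.
\end{proposition}

\begin{proof}
Call a bound \emph{good} if it depends only on $Q,\kappa,R$. Take $g\in C_c^\infty$ supported in the interior of $J\times\R^2$, with $\|g\|_2\le R$. We will let $g\to\bar f$ in $L^2$. Let $\bar w$ be the solution of
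\[
(\partial_t+\bar\cL)\bar w+H(\nabla\bar w)+g=0
\]
that vanishes after the support of $g$. It is smooth and has Gaussian decay on bounded time intervals. Lemma \ref{lem:PDE} gives good bounds on $\|\nabla\bar w\|_4$ and $\|\nabla^2\bar w\|_2$. Lemma \ref{lem:quad}(ii), followed by Lemma \ref{lem:key} for $\lambda|\nabla\bar w|^2$, gives
\begin{equation}\label{eq:good}
\sup_z\bar\DE_z\exp\Big(\lambda\int|\nabla\bar w|^2\Big)\le C(\lambda,Q,\kappa,R).
\end{equation}
Let $\tilde w,\tilde\DP,\cE$ be as in Lemma \ref{lem:smooth}. Then $\limsup\DE\cE^2$ has a good bound.

(Step 1) Fix $s\le0$ in $J$ and a start proportional to $\varphi\,m(s)$ with $\varphi\in C_c$. We claim that, for paths up to time $1$,
\begin{equation}\label{eq:TV}
\lim_{g\to\bar f}\ \limsup_n\|\DP'-\tilde\DP\|_{\rm TV}=0 .
\end{equation}

Given $\delta>0$, we first find bounded times $t_*$, after the support of $g$, such that $w(t_*,X_{t_*})$ is within $\delta$ of a constant with $\DP$-probability at least $1-\delta$. If $\sup J<\infty$, take $t_*=\sup J_n$. Otherwise fix $T\ge1$ after the support of $g$. By Lemma \ref{lem:quad}(ii), some $t_*\in[T,MT]$ satisfies
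\[
t_*\DE|\nabla w(t_*,X_{t_*})|^2\le C/\log M .
\]
A ball of radius $C_\delta\sqrt{t_*}$ contains $X_{t_*}$ with probability at least $1-\delta/2$. On it, the density of $X_{t_*}$ is comparable to $m/t_*$ for large $n$, with constants independent of $M$, because $k\to\bar p$. Now \eqref{eq:Sob} gives the required property when $M$ is large.

Put $Y=A^{f_n-g}_{s,t_*}+w(t_*,X_{t_*})$. By Lemmas \ref{lem:key} and \ref{lem:quad}(ii), all exponential moments of $Y-\DE Y$ are bounded, uniformly in $g$ and $t_*$. Lemma \ref{lem:hom}(i) and Lemma \ref{lem:key} for Brownian motion give
\[
\limsup\Var A^{f_n-g}_{s,t_*}\le C\|\bar f-g\|_2^2,
\]
again uniformly in $t_*$. Thus $Y-\DE Y$ is small in probability when $\delta$ and $\|\bar f-g\|_2$ are small.

The difference $v=w-\tilde w$ solves
\begin{equation}\label{eq:diff}
(\partial_t+\cL+Q\nabla\tilde w\cdot\nabla)v+H(\nabla v)+f_n-g+H(\nabla\tilde w)-H(\nabla\bar w)=0 .
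\end{equation}
Apply Lemma \ref{lem:quad}(i) under $\tilde\DP$ with $\Lambda=1+|Q|$, and then Lemma \ref{lem:smooth}(ii). We get
\[
\limsup\tilde\DE\int_s^{t_*}|\nabla v|^2\le\limsup\|\cE\|_{L^2(\DP)}\big\|\cosh(2\Lambda(Y-\DE Y))-1\big\|_{L^2(\DP)} .
\]
The right side is small. The relative entropy of $\tilde\DP$ with respect to $\DP'$ is $\frac12\tilde\DE\int|Q\nabla v|^2$, so Pinsker's inequality proves \eqref{eq:TV}.

(Step 2) We bound the second term of $\cR'$. Since $b'$ is regular, replacing the start at the origin by a diffuse start in a small ball changes $\DE'|X_1|^2$ by at most $1$. Also, $|X_1|^2$ is uniformly integrable under $\DP'$. By \eqref{eq:TV}, for $g$ close to $\bar f$,
\[
\limsup\DE'_{0,0}|X_1|^2\le2+\limsup(\DE\cE^2)^{1/2}(\DE|X_1|^4)^{1/2}.
\]
This bound is good by (H1).

(Step 3) We bound the first term of $\cR'$. By \eqref{eq:RH} and \eqref{eq:vol}, there are a ball $U$ and a number $\delta>0$, depending on $K$, with the following property. Any set $U'\subset U$ with $|U\setminus U'|\le\delta$ carries at least half of each of the measures $\rho_1m'(0)^{\pm4}\dd y$.

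Let $m''$ solve the forward equation for $b'$ with $m''(s)=m(s)$. If $\inf J>-\infty$, take $s=\inf J_n$. Then $m''$ is a multiple of $m'$. Otherwise take $s=-T$ and write
\[
(m''/m')(0,y)=\mathbf E'\big[(m/m')(s,X_s)\,\big|\,X_0=y\big].
\]
Normalize $m(s)$ and $m'(s)$ by their averages on $B(0,\sqrt T)$. By Lemma \ref{lem:HK}(i) and \eqref{eq:RH}, both $(m/m')^2$ and $m'/m$ then have bounded conditional expectation for $y\in U$. So the ratio is bounded below, by Jensen's inequality. Its oscillation on $U$ is $O(T^{-\alpha})$, by Lemma \ref{lem:HK}(iii). In both cases we can fix $s$ so that $\log(m''/m')(0,\cdot)$ has oscillation at most $1$ on $U$.

Let $\bar m$ solve the forward equation for $\bar\cL+\bar b\cdot\nabla$, where $\bar b=Q\nabla\bar w$, with $\bar m(s)=1$. Use \eqref{eq:TV} and Lemma \ref{lem:smooth}(iii), with $\varphi=1$ on a large ball. Distant starting points are negligible uniformly in $g$, by regularity of $b'$ and by \eqref{eq:good}. We obtain
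\begin{equation}\label{eq:mclose}
\lim_{g\to\bar f}\limsup_n\int_U|m''(0)-m(0)\bar m(0)|=0 .
\end{equation}

The function $\ell=\log\bar m$ satisfies $\ell(s)=0$ and
\[
|(\partial_t-\bar\cL)\ell|\le C|\nabla\ell|^2+|\bar b|^2+|\dv\bar b| .
\]
Lemma \ref{lem:PDE}, with time reversed, gives a good bound on $\|\nabla\ell(0)\|_2$. It also bounds the right side above in $L^2$. Hence $\ell_0=\langle\ell(0)\rangle_{B(0,1)}$ is bounded uniformly in $g$, for our fixed $s$.

By \eqref{eq:mclose} we can therefore fix $g$ so that, for large $n$ and suitable constants $c_n$,
\[
|\log m'-\log m-(\ell-\ell_0)-c_n|\le2\quad\text{at time $0$, on a set $U'$ as above.}
\]
It follows that
\[
\limsup e^{\mp4c_n}(\rho_1*(m')^{\pm4})(0,0)\le2e^8\kappa\int\rho_1\,e^{\pm4(\ell(0)-\ell_0)} .
\]
The Moser--Trudinger inequality on unit squares gives a good bound on the last integral. Multiplying the two bounds completes the proof.
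\end{proof}

\section{Proofs of Theorems \ref{th:EW} and \ref{th:point}}\label{sec:proof}

Assume $\hb^2\det Q<1$. Diffusive rescaling by a fixed factor preserves \eqref{eq:KPZ}, so it suffices to consider times in $[0,1]$. We reverse time and study the flat solution
\begin{equation}\label{eq:back}
\partial_th+\tfrac12\Delta h+H(\nabla h)+\beta\xi_\e=0,\qquad h(1)=0,\qquad b=Q\nabla h,
\end{equation}
for $0\le\beta\le\beta_\e$. The noise lives on a torus $\mathbb T$ of side $L$, and functions on $\mathbb T$ are lifted to $\R^2$. With the exponent $A_1$ of Lemma \ref{lem:crude} below, let $L$ be the smallest power of $2$ above $\e^{-4A_1}$, and let $r_0=\e^{3A_1}$. The exponent $A$ is fixed, large in terms of $A_1$.

For $\theta\in[0,1]$ and a function $F$ of the noise, $F_\theta$ is the same function of $\theta\xi+\sqrt{1-\theta^2}\,\xi'$, where $\xi'$ is an independent copy of $\xi$. Define
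\[
\tau(u)=\frac{\beta^2}{4\pi}\log_+\frac u{\e^2},\qquad D_\theta=\frac\theta{1-\theta(1-1/D)},\qquad\Theta_\theta=\partial_\theta D_\theta .
\]
Then $D_1=D$ and $\Theta_\theta(0)=1$. By \eqref{eq:ODE}, $(\log\Theta_\theta)'=2\mathsf cD_\theta$.

The theorems follow from two propositions.

\begin{proposition}\label{pr:apriori}
There is $K$ such that, for all small $\e$ and all $\beta\le\beta_\e$,
\begin{equation}\label{eq:hyp}
\IP(b\text{ is not $K$-regular})\le\e^A .
\end{equation}
\end{proposition}

\begin{proposition}\label{pr:flow}
There is $\kappa=\kappa(Q,\hb)$ with the following property. Suppose that \eqref{eq:hyp} holds for some $K$ along a sequence $\e\to0$, $0<\beta\le\beta_\e$. Rescale at points $z_n$ and radii $r_n\in[r_0,1]$ with $\tau(r_n^2)\to\tau$ and $J_n\to J$.
\begin{enumerate}
\item[(i)] Along a subsequence, almost surely, the drifts are eventually $K$-regular and homogenize to $\nu(\tau)$, where $\kappa^{-1}\le\nu(\tau)\le\kappa$. Moreover, all weak limit points of $m(0,\cdot)^{\pm4}$ in space, and of $m^2$ in space-time, are at most $\kappa$.
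\item[(ii)] If $r_n/\e\to\infty$ and $t$ is interior to $J$, then $(\phi_\e*m)(\phi_\e*m_\theta)(t,\cdot)\wto\Theta_\theta(\tau)$ in probability. The convolutions are taken before rescaling.
\end{enumerate}
\end{proposition}

Almost sure statements refer to any realization of the sequence of noises on one probability space.

\subsection{Heuristics and preliminaries}\label{sub:prelim}

If $b$ is regular, local observables at any scale have Malliavin derivative of order $\beta$. They are thus nearly deterministic, and $b$ homogenizes at every scale. A perturbation $f$ of the noise acts at large scales through $mf$, so the effective noise strength is determined by the local averages of $mm_\theta$.

The change of these averages from one scale to the next is given exactly by a covariance. The same holds for the diffusivity. First-order response theory therefore determines these changes to order $\beta^2$. Summing over $O(\beta^{-2})$ scales gives \eqref{eq:ODE}.

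Regularity must hold in polynomially many boxes in $1/\e$. By Gaussian isoperimetry, the noise is within distance $R/\beta_\e$ of a noise that is typical for any given box, where $R$ is a large constant. Proposition \ref{pr:large} then improves the regularity constant, and a continuity argument in $\beta$ closes the estimate.

We begin with crude bounds, which will be used on events of small probability.

\begin{lemma}\label{lem:crude}
There is $A_1\ge1$ such that the following holds for every period $L\ge2$. There is a random variable $S\ge1/\e$, with $\|S\|_{L^q(\IP)}\le C_q(\e^{-1}\log L)^{A_1}$ for all $q<\infty$, such that for all $t,\beta\in[0,1]$ and $f=\phi_\e*u$ with $\|u\|_{L^2([0,1]\times\mathbb T)}\le1$,
\[
\|h(t)\|_{C^3}+\|\log m(t)\|_{C^1}+\|w^f(t)\|_{C^2}+\|\mu(t)\|_\infty\le S .
\]
The bound on $h$ also holds for periodized data $h_0\in C_c^\infty$.
\end{lemma}

\begin{proof}
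Let $Z(t)=\int_t^1\xi_\e$ and $\Xi=1+\|Z\|_{C^{1/3}_tC^6_x}$. All $L^q$ norms of $\Xi$ are $O(\e^{-8}\sqrt{\log L})$. Let $Z'$ interpolate $Z$ linearly in time with mesh at most $\Xi^{-3}$ and of that order. Then $Z-Z'$ is bounded in $C^6_x$ by $2$, and $\partial_tZ'$ by $C\Xi^3$.

Differentiate the equation for $h-\beta(Z-Z')$ in space. The maximum principle and Gronwall's lemma bound its gradient by $C\Xi^3$. This also gives global existence. Heat kernel smoothing over times of order $\Xi^{-6}$ gives polynomial bounds on the higher derivatives. It does the same for $w^f$, starting from $|w^f|\le C/\e$.

By the Feynman--Kac formula, $m$ is the mean of $\exp(-\int\dv b)$ along the diffusion run backward with drift $-b$. Hence $|\log m|\le\|\dv b\|_\infty$. A variation $\dot b$ of the drift changes $\log m$ by the mean of $-\int\dot b\cdot\mathrm dW-\int\dv\dot b$ under a measure with density at most $\exp(2\|\dv b\|_\infty)$. By Jensen's inequality this is at most $C(1+\|\dv b\|_\infty)\sup_t\|\dot b(t)\|_{C^1}$. Take $\dot b=\partial_ib$ and $\dot b=Q\nabla w^f$.
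\end{proof}

We can now pass to the plane. Obtain the noise of period $L'$ by periodizing $\xi$ from the centered square of side $L'$. For $L'\ge\e^{-4A_1}$, compare the solutions of periods $L'$ and $2L'$. On $\{|x|\le L'/4\}$ their difference solves a linear equation with zero data and no source. Its drift is $O(\sqrt{L'})$, except with probability smaller than any power of $1/L'$. So the difference is $O(1/L')$ in $L^2(\IP)$ for $|x|\le L'/8$. The periodic solutions therefore converge along powers of $2$, and the limit is within $O(\e)$ of the solution of period $L$. It suffices to prove the theorems for the latter.

Let $\MD$ be the Malliavin derivative, with values in $L^2([0,1]\times\mathbb T)$. For $f=\phi_\e*u$ we have $\|f\|\le\|u\|_2$ and $\langle\MD h,u\rangle=\beta w^f$. Thus $\langle\MD F,u\rangle=\beta\dot F$ for functions $F$ of $b$. We use the standard formulas
\begin{equation}\label{eq:cov}
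\Cov(F,G_\theta)=\int_0^\theta\IE\langle\MD F,(\MD G)_{\theta'}\rangle\dd\theta',\qquad\Var F\le\IE\|\MD F\|^2,
\end{equation}
and the following criterion \cite[Chapters 2 and 5]{NP12}:
\begin{equation}\label{eq:CLT}
\int_0^1\langle\MD F_n,(\MD F_n)_\theta\rangle\dd\theta\xrightarrow{L^1}\sigma^2\quad\Longrightarrow\quad F_n-\IE F_n\xrightarrow{(d)}\mathcal N(0,\sigma^2).
\end{equation}

The nonlinearity is not renormalized, because of the Galilean invariance of the equation \cite{KPZ}.

\begin{lemma}\label{lem:Ward}
$\IE\,\Gamma(s,x;t)=(t-s)Q$.
\end{lemma}

\begin{proof}
Let $h^v$ solve the equation on $[s,t]$ with terminal data $h(t,x)+v\cdot x$. Then
\[
h^v(u,x)=v\cdot x+(t-u)H(v)+\check h\big(u,x+(t-u)Qv\big),
\]
where $\check h$ has terminal data $h(t)$ and is driven by a sheared noise. That noise has the same law as $\xi_\e$ and is independent of $h(t)$. Hence $\IE h^v(s,x)=v\cdot x+(t-s)H(v)+\IE h(s,0)$. Differentiating the equation at $v=0$ gives $\partial_vh^v=\Phi$ and $\partial^2_vh^v=\Gamma$. Lemma \ref{lem:crude} justifies differentiation under the expectation.
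\end{proof}

\subsection{Proof of Proposition \ref{pr:flow}}

Throughout this subsection we assume \eqref{eq:hyp}, and constants may depend on $K$. For a positive field $\chi$ put $\ell_u(\chi)=\log\rho_u*\chi$. Before rescaling, define at time $t$
\begin{align*}
c_\pm(t,u)&=\IE\big[\ell_u(m^{\pm4})\mp4\ell_u(m)\big],\\
c_\theta(t,u)&=\IE\big[\ell_u(mm_\theta)-\ell_u(m)-\ell_u(m_\theta)\big],
\end{align*}
and define the annealed diffusivity of an interval by
\[
\Sigma([s,t])=(t-s)^{-1}\,\IE\,\DE_{s,0}[X_t\otimes X_t].
\]
By Lemma \ref{lem:crude}, $c_\pm$, $c_\theta$ and $\Sigma-I$ are uniformly $o(1)$ when $u$, respectively $t-s$, is at most $4r_0^2$. For a field that is stationary in space, the heat equation gives
\begin{equation}\label{eq:heat}
\partial_u\IE\,\ell_u(\chi)=\tfrac12\IE|\nabla\ell_u(\chi)|^2,\qquad\IE\nabla\ell_u(\chi)=0 .
\end{equation}

After rescaling at a radius in $[r_0,1]$, an \emph{observable} is one of the following, at fixed arguments:
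\begin{itemize}
\item $\DE_{s,x}g(X_t)$, with $g$ continuous of at most quadratic growth, or $\Gamma(s,x;t)$;
\item $\nabla\ell_1(\chi)$, for $\chi\in\{m,m^{\pm4},mm_\theta\}$;
\item the expressions inside the expectations defining $c_\pm$ and $c_\theta$, with $u=1$.
\end{itemize}
On the event of regularity, Lemma \ref{lem:resp} and \eqref{eq:RH} give $\|\MD F\|\le C\beta$ for each observable $F$. For the last two types, the additive constant in $\mu$ cancels. Off this event, $\|\MD F\|/\beta$ is bounded by a fixed power of $S/r_0$. Since $A$ is large,
\begin{equation}\label{eq:conc}
\IE\|\MD F\|^4\le C\beta^4,\qquad\Var F\le C\beta^2 .
\end{equation}
We discard the irregular event in the same way below.

\begin{lemma}\label{lem:compact}
For any $z_n$ and $r_n\in[r_0,1]$, there is a subsequence along which, almost surely, the drifts are eventually $K$-regular and homogenize to a deterministic $a(\cdot)$ with $c\le a\le C$. At each rescaled time, in probability,
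\[
m^{\pm4}-e^{c_\pm}\wto0,\qquad mm_\theta-e^{c_\theta}\wto0 ,
\]
where $c_\pm,c_\theta$ are evaluated at the corresponding original time and at $u=r_n^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:hyp} and \eqref{eq:conc}, along a subsequence the drifts are eventually regular and a countable dense family of the observables $\DE_{s,x}g(X_t)$ has deterministic almost sure limits. Lemma \ref{lem:HK} and \eqref{eq:disp} give equicontinuity and tightness. So the diffusions converge to a continuous Markov process with deterministic transition kernels.

These kernels are translation invariant and symmetric, since their expectations before the limit are. The limit is thus a centered Gaussian process with independent increments. Its covariance over $[s,t]$ is at most $C(t-s)$ by \eqref{eq:disp}. It is at least $c(t-s)$ by the $L^4$ bound on the density. This proves (H1). Lemma \ref{lem:Ward} and \eqref{eq:conc} give (H3).

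By \eqref{eq:heat} and \eqref{eq:conc}, $\nabla\ell_1(\chi)\to0$ in $L^2_{\rm loc}$ in probability. A nonnegative measure whose convolution with a Gaussian is constant is a multiple of Lebesgue measure, by uniqueness of Laplace transforms. So every weak limit of $\chi$ is constant. For $m(0,\cdot)$ the constant is $1$ by normalization. Then (H1) and the same uniqueness give (H2) at all times. The remaining constants are identified by \eqref{eq:conc} for the last type of observable.
\end{proof}

Work along such a subsequence. If $F=\DE_{s,x}g(X_t)$ or $F=\nabla\ell_1(m)$, Lemma \ref{lem:resplim} shows that $\dot F\to\langle g_F,\bar f\rangle$ whenever $f_n\wto_m\bar f$. The deterministic function $g_F\in L^2(J\times\R^2)$ is given by \eqref{eq:resp1} in the first case and by $\nabla\rho_1*\bar\mu$ in the second. Put $D^n_\theta(t)=\int_0^\theta e^{c_{\theta'}}\dd\theta'$, with $c_{\theta'}$ evaluated as in Lemma \ref{lem:compact}.

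\begin{lemma}\label{lem:covlim}
Let $F,G$ be observables of these two kinds.
\begin{enumerate}
\item[(i)] Up to errors $o(\beta)$ in $L^2(\IP)$, $\nabla\ell_1(m^{\pm4})=\pm4\nabla\ell_1(m)$ and $\nabla\ell_1(mm_\theta)=\nabla\ell_1(m)+\nabla\ell_1(m_\theta)$.
\item[(ii)] If $r_n/\e\to0$, then $\Var F=o(\beta^2)$.
\item[(iii)] If $r_n/\e\to\infty$, then $\phi_\e*m-m\to0$ in $L^2_{\rm loc}$ in probability at each time, and
\[
\beta^{-2}\Cov(F,G_\theta)=\int_JD^n_\theta(t)\int g_F\,g_G\dd x\dd t+o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\|u_n\|_2\le1$, where $u_n$ may depend on the noise, and let $f_n$ be the rescaling of $\phi_\e*u_n$. Weak limits of $m^2$ are bounded, by \eqref{eq:RH} and (H2), and the rescaled period tends to infinity. So along subsequences $f_n\wto_m\bar f$ with $\|\bar f\|_2\le C$.

(i) The weights converge weakly to constants and are bounded in $L^{1+\alpha}_{\rm loc}$, while $\mu$ converges strongly. Thus the two sides have the same limiting response, to either of the two noises. Their difference is centered and has Malliavin derivative $o(\beta)$. Apply \eqref{eq:cov} and \eqref{eq:conc}.

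(ii) Here $f_n$ is $O(r_n/\e)$ in $L^2_{\rm loc}$. Hence $\bar f=0$ and $\|\MD F\|=o(\beta)$.

(iii) By \eqref{eq:heat}, $u\partial_uc_\pm$ is always $O(\beta^2)$ for $u\ge r_0^2$. By (i) and (ii) it is $o(\beta^2)$ when $u/\e^2\to0$. Since $\beta^2\log(1/r_0)$ is bounded, $c_\pm(t,\e^2)\to0$. Now
\[
(c_++c_-)(t,\e^2)=\IE\log\iint\rho_{\e^2}(y)\rho_{\e^2}(y')\cosh\Big(4\log\frac{m(t,y)}{m(t,y')}\Big)\dd y\dd y' .
\]
So $\log m$ is asymptotically constant in measure at scale $\e$. Stationarity and \eqref{eq:RH} give the first claim.

Consequently $\langle g,\bar f\rangle=\lim\langle mg,u_n\rangle$ for $g\in C_c^\infty$, in rescaled variables. As $u_n$ was arbitrary,
\[
\limsup\|\beta^{-1}\MD F-mg\|_2\le C\|g_F-g\|_2
\]
almost surely along a further subsequence. Insert this, and the same bound for $G$, in \eqref{eq:cov}. The formula follows from Lemma \ref{lem:compact} and the uniform integrability in \eqref{eq:conc}.
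\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:flow}]
Let $\mathrm{err}(u)$ be the supremum of the two quantities
\begin{align*}
&|\Sigma([s,s+v])-\nu(\tau(v))|&&\text{over all $s$ and }v\le u,\\
&|c_\theta(t,v)-\log\Theta_\theta(\tau(v))|&&\text{over all $\theta,t$ and }v\le u\wedge t\wedge(1-t).
\end{align*}
We show that $\mathrm{err}(1)\to0$. Take any sequence $(t,u,\theta)$ with $\e^2\ll u\ll t\wedge(1-t)$, and rescale at $(t,0)$ with $r_n^2=u$. Then $J=\R$. By Lemma \ref{lem:covlim}(iii), covariances are computed as if $\bar f$ were a white noise of intensity $\beta^2D^n_\theta$. For a Fourier variable $\omega$, put
\[
\mathsf e(s,s')=\exp\Big(-\frac12\int_s^{s'}\omega\cdot a\omega\Big),\qquad
\mathcal C_\theta(s,s')=\int_{s\vee s'}^\infty D^n_\theta(v)\,\mathsf e(s,v)\,\mathsf e(s',v)\dd v .
\]
The field $\mathsf v$ of Lemma \ref{lem:resplim} then has spectral covariance $\beta^2(Q\omega\otimes Q\omega)\,\mathcal C_\theta$.

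(Step 1: the noise.) By \eqref{eq:heat}, Lemma \ref{lem:covlim} and \eqref{eq:resp2},
\begin{align}
\beta^{-2}u\partial_uc_\theta&=\beta^{-2}\IE\big[\nabla\ell_1(m)\cdot\nabla\ell_1(m_\theta)\big]+o(1)\notag\\
&=\int\frac{\mathrm d\omega}{4\pi^2}|\omega|^2e^{-|\omega|^2}(\omega\cdot Q\omega)^2\iint_{s,s'<0}\mathsf e(s,0)\mathsf e(s',0)\,\mathcal C_\theta(s,s')+o(1).\label{eq:inc1}
\end{align}

(Step 2: the diffusivity.) Let
\[
\delta\Sigma=\Sigma([t-u,t+u])-\tfrac12\Sigma([t-u,t])-\tfrac12\Sigma([t,t+u]).
\]
Fix a unit vector $\mathsf n$. In rescaled variables put $g(y)=(\mathsf n\cdot y)^2$, $p(y)=p(-1,0;0,y)$ and $\psi(y)=\DE_{0,y}g(X_1)$. The annealed increments are centered, so Chapman--Kolmogorov gives the exact identity
\[
2\,\mathsf n\cdot\delta\Sigma\,\mathsf n=\int\Cov(p(y),\psi(y))\dd y .
\]
Since $p(y)$ is not an observable, we introduce $\mathcal J(\sigma)=\int\Cov(\rho_{2\sigma}*p,\psi)$. Then $\mathcal J'(\sigma)=-\int\Cov(\nabla\rho_\sigma*p,\nabla\rho_\sigma*\psi)$. For $\sigma\le1$, Lemma \ref{lem:resp}(i) bounds the Malliavin derivatives of the two factors on the regular event by
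\[
C_q\beta\,\sigma^{-3/2+1/q}(\rho_{2\sigma}*p)(y)^{1/q}\qquad\text{and}\qquad C\beta\,\sigma^{(\alpha-1)/2}(1+|y|)^2 .
\]
On that event $\int e^{|y|}p^2\le C$. Taking $q$ close to $1$ gives $|\mathcal J'(\sigma)|\le C\beta^2\sigma^{\alpha/4-1}$. In particular $\delta\Sigma=O(\beta^2)$, and this bound holds for all $u\ge r_0^2$.

Apply Lemma \ref{lem:covlim}(iii) and \eqref{eq:resp1} to $\mathcal J(\sigma)$, and then let $\sigma\to0$. Up to $o(\beta^2)$, the result is the mean, over the Gaussian field $\mathsf v$, of
\[
\int_{-1}^0\!\mathrm ds\int_0^1\!\mathrm ds'\ \bar p_{-1,s}*\Big(\mathsf v(s)\cdot\nabla\bar p_{s,s'}*\big(\mathsf v(s')\cdot\nabla g\big)\Big)(0).
\]
In Fourier variables this reads
\begin{align}
\beta^{-2}\,\mathsf n\cdot\delta\Sigma\,\mathsf n=\int\frac{\mathrm d\omega}{4\pi^2}&\int_{-1}^0\!\mathrm ds\int_0^1\!\mathrm ds'\ \mathsf e(s,s')\,\mathcal C_1(s,s')\notag\\
&\times\Big[(\mathsf n\cdot Q\omega)^2-(\mathsf n\cdot Q\omega)(\omega\cdot Q\omega)\int_s^{s'}\mathsf n\cdot a\omega\Big]+o(1).\label{eq:inc2}
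\end{align}
For $\sigma>0$ the formula is the same, with $2\sigma I$ added to $\int_s^{s'}a$ outside $\mathcal C_1$. So the limit $\sigma\to0$ is justified by dominated convergence.

(Step 3: evaluation.) Suppose first that $a\equiv\nu$ and $D^n_\theta\equiv D_\theta$. Then $\mathcal C_\theta(s,s')=D_\theta\,\mathsf e(s,s')/(\omega\cdot\nu\omega)$ for $s<s'$. The double time integral in \eqref{eq:inc1} equals $2D_\theta/(\omega\cdot\nu\omega)^3$. Substitute $\omega\mapsto\nu^{-1/2}\omega$ and use the averages over the unit circle
\[
\langle\omega_i\omega_j\rangle=\tfrac12\delta_{ij},\qquad\langle\omega_i\omega_j\omega_k\omega_l\rangle=\tfrac18(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}).
\]
The integral in \eqref{eq:inc1} becomes $2\mathsf cD_\theta/4\pi$. In \eqref{eq:inc2}, the integral over $\omega$ is
\[
\frac{D}{4\pi(s'-s)\sqrt{\det\nu}}\cdot\frac18\,\mathsf n\cdot\big(2Q\nu^{-1}Q-\tr(\nu^{-1}Q)Q\big)\mathsf n,
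\]
and $\int_{-1}^0\int_0^1(s'-s)^{-1}=2\log2$.

Both integrals are Lipschitz functions of $(a,D^n_\theta)$ in the supremum norm, on bounded sets where $a\ge c$. Indeed, the change of $\mathsf e(s,s')$ is at most $Ce^{-c(s'-s)|\omega|^2}$ times the change of $a$. Moreover, $a$ and $D^n_\theta$ differ from $\nu(\tau(u))$ and $D_\theta(\tau(u))$ by at most $C\,\mathrm{err}(u)+o(1)$ on bounded time intervals. Comparing with \eqref{eq:ODE}, we conclude that
\begin{equation}\label{eq:incs}
\begin{aligned}
u\partial_uc_\theta&=\frac{\beta^2}{4\pi}\Big[(\log\Theta_\theta)'(\tau(u))+O(\mathrm{err}(u))+o(1)\Big],\\
\delta\Sigma&=\frac{\beta^2\log2}{4\pi}\Big[\nu'(\tau(u))+O(\mathrm{err}(u))+o(1)\Big].
\end{aligned}
\end{equation}

(Step 4: summation.) The sequence was arbitrary. So \eqref{eq:incs} holds uniformly for $M\e^2\le u\le(t\wedge(1-t))/M$, with an error $o(1)$ as $\e\to0$ and then $M\to\infty$. For $r_0^2\le u\le\e^2/M$, the left sides are $o(\beta^2)$ in the same sense, by Lemma \ref{lem:covlim}(ii). In the remaining cases they are $O(\beta^2)$.

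Integrate the first relation in $u$, and sum the second over the dyadic subdivisions of an interval. In the $j$th subdivision, a fraction at most $CM2^{-j}$ of the intervals is too close to $\{0,1\}$. So the remaining cases contribute $O(\beta^2\log M)$ in total, and
\[
\mathrm{err}(u)\le o(1)+C\beta^2\int_{r_0^2}^u\mathrm{err}(v)\frac{\mathrm dv}v .
\]
Since $\beta^2\log(1/r_0)$ is bounded, Gronwall's lemma gives $\mathrm{err}(1)\to0$.

It follows that $a\equiv\nu(\tau)$ for every rescaling. At interior times $c_\theta\to\log\Theta_\theta(\tau)$, because changing $u$ by a fixed factor changes $c_\theta$ by $O(\beta^2)$. With Lemmas \ref{lem:compact} and \ref{lem:covlim}(iii), this proves (ii).

For general $J$, the limit of $\beta^{-2}\IE|\nabla\ell_1(m)|^2$ is the integral \eqref{eq:inc1} with $\theta=1$ and times restricted to $J$. Its integrand is nonnegative, so it is at most $2\mathsf cD/4\pi$. Integrating \eqref{eq:heat} and using Lemma \ref{lem:covlim}(i), we obtain $\sup_{t,u}c_\pm\le C(Q,\hb)+o(1)$. This constant does not depend on $K$. Lemma \ref{lem:compact} now gives the bounds on $m^{\pm4}$. The bound on $m^2$ follows by integration in time and Cauchy--Schwarz.
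\end{proof}

\subsection{Proof of Proposition \ref{pr:apriori}}

The event $\{S\le\e^{-2A_1}\}$ fails with probability smaller than any power of $\e$. On this event, $\cR\le4$ for $r\le r_0$. For $r\ge r_0$, the function $\log\cR$ is H\"older continuous in $(z,r)$ with a constant polynomial in $1/\e$. So there is a deterministic set of at most $\e^{-A_2}$ pairs $(z,r)$, with $r\ge r_0$, whose maximum $\mathcal K=\max\cR(z,r)$ satisfies $\sup\cR\le4\vee2\mathcal K$ on this event. By Lemma \ref{lem:crude} we may also assume $\IE\|\MD\log\mathcal K\|^4\le\e^{-A_2}$.

Choose $R$ so large that $\exp(-R^2/2\beta_\e^2)\le\e^{2A_2+4A+8}$ for small $\e$. Take $\kappa$ from Proposition \ref{pr:flow} and $K_0=K_0(Q,\kappa,\sqrt\kappa R)$ from Proposition \ref{pr:large}. Put
\[
K=2(K_0+2),\qquad\zeta=(\mathcal K-K_0-1)_+\wedge1 .
\]
We claim that, for small $\e$ and all $0<\beta\le\beta_\e$,
\begin{equation}\label{eq:boot}
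\IE\zeta\le\e^{A+1}\quad\Longrightarrow\quad\IE\zeta\le\tfrac12\e^{A+1}.
\end{equation}
The function $\beta\mapsto\IE\zeta$ is continuous and vanishes at $0$. So \eqref{eq:boot} gives $\IE\zeta\le\e^{A+1}$ for all $\beta\le\beta_\e$, and this inequality implies \eqref{eq:hyp}.

Assume the left side of \eqref{eq:boot}, and hence \eqref{eq:hyp}. We first show that for small $\e$ and every pair $(z,r)$ with $r\in[r_0,1]$,
\begin{equation}\label{eq:rare}
\IP\big(b\text{ is $K$-regular and }\cR(z,r)\ge K_0+1\big)\le\exp(-R^2/2\beta_\e^2).
\end{equation}
Suppose this fails along a sequence $(\e,\beta,z_n,r_n)$, and let $\mathcal B_n$ be the event in \eqref{eq:rare}. The Gaussian isoperimetric inequality \cite{B75} implies that the Cameron--Martin $l$-neighborhood of a set of probability at least $e^{-l^2/2}$ has probability at least $1/2$. So with probability at least $1/2$ there is $u_n$ with
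\[
\|u_n\|_2\le R/\beta_\e,\qquad\xi+u_n\in\mathcal B_n .
\]

Pass to the subsequence of Proposition \ref{pr:flow}(i). With probability at least $1/2$, such a $u_n$ exists for infinitely many $n$. Fix an outcome for which this holds together with the conclusions of Proposition \ref{pr:flow}(i). Let $f_n$ be the rescaling of $\beta\phi_\e*u_n$. Along a further subsequence, $f_n\wto_m\bar f$ with $\|\bar f\|_2\le\sqrt\kappa R$. The difference of the solutions driven by $\xi+u_n$ and by $\xi$ is the function $w$ of Proposition \ref{pr:large}. That proposition gives $\limsup\cR'(z_n,r_n)\le K_0$, which contradicts $\xi+u_n\in\mathcal B_n$. This proves \eqref{eq:rare}.

By a union bound, $\IP(K_0+1\le\mathcal K\le K_0+2)\le2\e^{A_2+4A+8}$. The derivative $\MD\zeta$ vanishes outside this event. Also $\IP(\zeta>0)\le1/2$, so that $(\IE\zeta)^2\le\Var\zeta$. By \eqref{eq:cov} and Cauchy--Schwarz,
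\[
(\IE\zeta)^2\le\IE\|\MD\zeta\|^2\le C\big(\e^{-A_2}\,\e^{A_2+4A+8}\big)^{1/2}=C\e^{2A+4}.
\]
This proves \eqref{eq:boot}.\qed

\subsection{Gaussian limits}

We now take $\beta=\beta_\e$. Propositions \ref{pr:apriori} and \ref{pr:flow} apply to every sequence $\e\to0$. So a limit that holds along every homogenizing sequence holds in probability.

\begin{proof}[Proof of Theorem \ref{th:EW}]
Take $z_n=(0,0)$ and $r_n=1$, so that $\tau=\hb^2$. In reversed time, the solution with data $h_0$ is $h+w$, where $(\partial_t+\cL)w+H(\nabla w)=0$ and $w(1)$ is the periodization of $h_0$. Let $\DP'=\cE'\DP$ be the law of the diffusion with drift $b+Q\nabla w$. On the regular event, Lemma \ref{lem:quad}(iii) bounds $\cE'$ in every $L^q$, uniformly in the starting point.

Along a homogenizing sequence, apply Lemma \ref{lem:smooth} with $\bar w(t)=\bar h(1-t)$. The difference $v=w-\tilde w$ solves \eqref{eq:diff} with $f_n=g=0$. Its terminal data are bounded and vanish for $|x|\le L/2$. Lemmas \ref{lem:quad}(i) and \ref{lem:smooth}(ii) give $v(z)\to0$ and $\tilde\DE_z\int|\nabla v|^2\to0$. Therefore
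\begin{equation}\label{eq:wlim}
w(z)\to\bar w(z),\qquad\|p'(z;t,\cdot)-m(t,\cdot)\,\bar p^{\,\bar w}(z;t,\cdot)\|_1\to0 .
\end{equation}

Let $F=\beta^{-1}\int\varphi\,(h+w)(s,\cdot)$. Its Malliavin derivative is the periodization of $\phi_\e*p^\varphi$, where $p^\varphi(t,y)=1_{t>s}\int\varphi(x)p'(s,x;t,y)\dd x$. Define $\bar p^\varphi$ from $\bar p^{\,\bar w}$ in the same way. We have
\[
p^\varphi/m=\mathbf E\big[\cE'\,(\varphi/m)(s,X_s)\,\big|\,X_t=\cdot\,\big].
\]
On the regular event, Jensen's inequality and \eqref{eq:RH} give $\int e^{\lambda|y|}m\,|p^\varphi/m|^4\le C_\lambda$. H\"older's inequality then gives $\int e^{|y|}|p^\varphi|^{9/4}\le C$, uniformly in $t$. So periodization has a negligible effect, and \eqref{eq:wlim} improves to $\|p^\varphi-m\bar p^\varphi\|_2\to0$.

Let $F_1,F_2$ be two such variables, possibly with different $s,\varphi,h_0$. Proposition \ref{pr:flow}(ii) yields
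\[
\int_0^1\langle\MD F_1,(\MD F_2)_\theta\rangle\dd\theta\to\int_0^1\Theta_\theta(\hb^2)\dd\theta\iint\bar p^{\varphi_1}\bar p^{\varphi_2}=D(\hb^2)\iint\bar p^{\varphi_1}\bar p^{\varphi_2}
\]
in probability. The integrand is bounded when both drifts are regular and is always $O(\e^{-2})$. So the convergence holds in $L^1$. By Duhamel's formula, the limit is the covariance of the corresponding averages of $\mathscr U$. Apply \eqref{eq:CLT} to linear combinations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:point}]
Let $\hb^2\det Q<1$. The derivative $\MD h(s,x)$ is the periodization of $\beta\phi_\e*p(s,x;\cdot)$. On the regular event, its squared $L^2$ norm at time $t$ is at most $C\beta^2/((t-s)\vee\e^2)$, by Lemma \ref{lem:HK}(i). This gives the uniform variance bound.

By scaling and \eqref{eq:wlim}, it remains to find the limit law of $F=h(0,0)$. Fix $\tau\in(0,\hb^2)$ and choose $t$ with $\tau(t)=\tau$. Rescale at the origin with $r_n^2=t$. Since $k\to\bar p$, Proposition \ref{pr:flow}(ii) gives
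\[
t\int(\phi_\e*p)(\phi_\e*p_\theta)(0,0;t,y)\dd y\to\frac{\Theta_\theta(\tau)}{4\pi\sqrt{\det\nu(\tau)}}
\]
in probability. We have $\mathrm d\tau=\beta^2\dd t/4\pi t$, and times $t\le\e^2$ contribute $O(\beta^2)$. By dominated convergence,
\[
\int_0^1\langle\MD F,(\MD F)_\theta\rangle\dd\theta\xrightarrow{L^1}\int_0^{\hb^2}\frac{D(\tau)}{\sqrt{\det\nu(\tau)}}\dd\tau=\sigma^2(\hb).
\]
Now \eqref{eq:CLT} gives the Gaussian limit, and \eqref{eq:cov} gives $\Var F\to\sigma^2(\hb)$.

Finally let $\hb^2\det Q\ge1$, and take $0<\lambda<(\hb^2\det Q)^{-1}$. By scaling, $h^0_\e(\e^{2-2\lambda},0)$ has the law of the flat solution at time $1$ with mollification scale $\e^\lambda$ and the same $\beta_\e$. That equation has parameter $\sqrt\lambda\,\hb$, which is subcritical. Hence
\[
\liminf_{\e\to0}\ \sup_{t\le1}\Var h^0_\e(t,0)\ge\sigma^2(\sqrt\lambda\,\hb).
\]
The right side tends to infinity as $\lambda\uparrow(\hb^2\det Q)^{-1}$.
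\end{proof}

\end{document}
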